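\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}

\title{Counting collisions in degenerate billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Point particles in $\R^d$, $d\ge2$, with elastic binary collisions form a degenerate billiard: the scattering angle at a collision is arbitrary. We prove that the largest number of collisions of $N$ identical particles lies between $2^{N/228}$ and $50^N$ in every dimension $d\ge2$. The bounds available before were quadratic from below and superexponential from above. We also show that, up to relabelling, every planar trajectory of this billiard is shadowed by collision free solutions of the Newtonian $N$ body problem with small equal masses. Hence the same two bounds hold for the largest number of binary encounters in this limit of the $N$ body problem.
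\end{abstract}

\section{Billiards of point particles}

\subsection{Definitions}

Let $N$ particles with masses $m_1,\dots,m_N$ move freely in $\R^d$. We give the configuration space $(\R^d)^N$ the norm $\|q\|^2=\sum m_i|q_i|^2$ and take as a scatterer the set
$$
\Delta=\{q:\ q_i=q_j \mbox{ for some } i\ne j\}.
$$
It has codimension $d$. For $d\ge2$ this is a degenerate billiard in the sense of Bolotin \cite{Bol}. F\'ejoz, Knauf and Montgomery \cite{FKM} call it the $N$ body billiard.

A continuous path $q:[\alpha,\beta]\to(\R^d)^N$ will be called \emph{binary} if it meets $\Delta$ at finitely many times, all in $(\alpha,\beta)$, and three particles are never at one point. A \emph{collision} is a pair $(t,\{i,j\})$ with $i\ne j$ and $q_i(t)=q_j(t)$. Disjoint pairs may collide at the same time.

\begin{dfn}
A binary path is a collision chain if each particle moves uniformly between its own collisions, and each collision preserves the total momentum and the total kinetic energy of the colliding pair.
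\end{dfn}

Let $w_-$ and $w_+$ be the relative velocity $\dot q_i-\dot q_j$ before and after a collision. The reflection law says that the center of mass of the pair keeps its velocity and
\begin{equation}
\label{eq:law}
|w_+|=|w_-|\ne0 .
\end{equation}
The angle between $w_-$ and $w_+$ is called the scattering angle. The law puts no restriction on it.

\begin{rem}
\label{rem:label}
We allow $w_+=w_-$. For equal masses this does not affect the count of collisions. Indeed, interchanging the labels of the two particles after a collision gives another chain, with $w_+$ replaced by $-w_+$. So we can arrange either that $w_+\ne w_-$ at all collisions, or that $w_+\ne-w_-$ at all collisions.
\end{rem}

\subsection{Number of collisions}

Let $K(N,d)$ be the largest number of collisions in a chain of $N$ particles of equal mass in $\R^d$. It is nondecreasing in $N$ and $d$. On a line the particles exchange velocities, and $K(N,1)=N(N-1)/2$.

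\begin{thm}
\label{thm:main}
For all $N\ge3$ and $d\ge2$,
$$
2^{N/228}\le K(N,d)\le 50^N .
$$
\end{thm}

Thus $\ln K(N,d)$ is of order $N$, uniformly in the dimension. The lower bound is proved in section \ref{sec:lower}. The upper bound is a special case of the next theorem.

\begin{thm}
\label{thm:upper}
Let $\kappa=\max m_i/\min m_i$. In any dimension, a collision chain of $N$ particles has at most $(50\sqrt\kappa)^N$ collisions.
\end{thm}

The question goes back to Sinai, who asked it for hard balls. Finiteness was proved by Vaserstein \cite{Vas} and Galperin \cite{Gal}. Burago, Ferleger and Kononenko \cite{BFK} found a uniform bound, of the form $N^{CN^2}$ for identical balls, and Burdzy \cite{Bur} lowered it to $N^{C_dN}$.

For point particles a uniform bound is deduced in \cite{FKM} from the work of Burago, Ferleger and Kononenko. The problem of finding the smallest bound is pointed out there, together with the problem of describing all possible sequences of collisions. Gasiorek \cite{Gas} treats three particles in the plane. Upper bounds for balls carry over to generic chains of points, because such chains are nondegenerate \cite{FKM} and so are shadowed by small balls \cite[Theorem 2.3]{Bol}. To our knowledge, nothing better than $N^{C_dN}$ was known for points.

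Lower bounds do not carry over. For identical balls there is a cubic example of Burdzy and Duarte \cite{BD}, an exponential example in $\R^3$ of Burago and Ivanov \cite{BI}, and a recent exponential example in the plane of Qiu \cite{Qiu}. All of them use clusters of almost touching balls, whose contacts fix the directions of the impulses. If the radius is sent to zero, such a cluster shrinks to a single multiple collision. For identical points we know of no earlier lower bound growing faster than $N^2$.

We follow the plan of \cite{Bol}. A trajectory is first built in the degenerate billiard, where every scattering angle can be chosen at will, and then true orbits are recovered by shadowing. Since the chain does not depend on the size or shape of the particles, it can be realized by gravitating point masses. This is done in section \ref{sec:newton}.

\begin{rem}
The constants $228$ and $50$ are not optimized, and we do not determine the base of the exponential. No new bound for hard balls of a fixed size is claimed.
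\end{rem}

\subsection{Angular length}

Normalize the masses so that $1\le m_i\le\kappa$, and fix a collision chain. A set $S$ of particles is \emph{isolated} on $J=[a,b]$ if none of them collides with a particle outside $S$ at a time in $(a,b)$.

Let $S$ be isolated on $J$ and $|S|\ge3$. Denote by $x_S(t)$ the configuration of $S$ relative to its center of mass. There are no triple collisions, so $x_S\ne0$. Define the \emph{angular length} $\theta(S,J)$ as the length of the spherical curve $x_S(t)/\|x_S(t)\|$, $t\in J$. It is additive in $J$.

The next lemma is the usual unfolding argument, compare \cite{Sinai,BFK}.

\begin{lem}
\label{lem:pi}
We have $\theta(S,J)<\pi$. If $\|x_S(a)\|=\|x_S(b)\|=1$, then the length of the curve $x_S(t)$, $t\in J$, is at most $\theta(S,J)$.
\end{lem}

\begin{proof}
Write $x=x_S$. The speed $\|\dot x\|$ is constant. The product $\langle x,\dot x\rangle$ is continuous, since colliding particles have the same position and their total momentum is preserved. Hence $\|x\|^2$ is a quadratic polynomial in $t$, and there is a uniform motion $z(t)$ in a plane with $|z|=\|x\|$ and $|\dot z|=\|\dot x\|$.

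These two quantities determine the angular speed. So $\theta=\theta(S,J)$ is the angle under which the segment $z(J)$, which misses the origin, is seen from the origin. If its ends are on the unit circle, its length is $2\sin(\theta/2)\le\theta$.
\end{proof}

The normalization in Lemma \ref{lem:pi} can always be achieved by the classical projective change of variables (see e.g.\ \cite{Serre}). For a positive affine function $\lambda(t)$ on $J$ put
\begin{equation}
\label{eq:proj}
\tilde q_i=\frac{q_i}{\lambda},\qquad d\tilde t=\frac{dt}{\lambda^2},\qquad\mbox{so that}\quad
\frac{d\tilde q_i}{d\tilde t}=\lambda\dot q_i-\dot\lambda q_i .
\end{equation}
Uniform motions go to uniform motions. At a collision all the velocities involved undergo the same similarity, so the reflection law is preserved. The angular lengths of all subsystems are unchanged.

The main point is the second inequality below: removing a few particles increases the angular length by a factor which does not depend on the size of the system.

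\begin{lem}
\label{lem:key}
Let $S$ be isolated on $J$, $|S|=n\ge3$. Suppose that the graph with vertices $S$, whose edges are the collisions during $J$, is connected. Then
\begin{equation}
\label{eq:low}
\theta(S,J)\ge\frac1{2n\sqrt\kappa}.
\end{equation}
If moreover $S'\subset S$ is isolated on $J$ and $|S'|=n-k\ge3$, $k\ge1$, then
\begin{equation}
\label{eq:sub}
\theta(S',J)\le20k\sqrt\kappa\;\theta(S,J).
\end{equation}
\end{lem}

\begin{proof}
Simultaneous collisions involve disjoint pairs, so $a<b$. By (\ref{eq:proj}) we may assume that $x=x_S$ satisfies $\|x(a)\|=\|x(b)\|=1$. Then the length $l$ of the curve $x$ is at most $\theta(S,J)$.

Let $l_i$ be the length of the path $x_i$ of the $i$-th particle. Since $\|\dot x\|$ is constant,
$$
\sum l_i^2\le(b-a)\int_a^b\|\dot x\|^2\,dt=l^2 .
$$
If $i$ and $j$ collide during $J$, then $|x_i(a)-x_j(a)|\le l_i+l_j$. So if $i$ and $j$ are joined in the graph by a simple path with $p$ vertices, then
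\begin{equation}
\label{eq:path}
|x_i(a)-x_j(a)|\le2\sqrt p\,l .
\end{equation}
The moment of inertia about the center of mass does not exceed the moment about any other point. Taking the position of one of the particles as this point, we get $1\le\kappa n\cdot4nl^2$. This gives (\ref{eq:low}).

Now take the center of mass of $S'$ as the reference point, and put $r(t)=\|x_{S'}(t)\|$. At time $a$, each particle of $S'$ is within $r(a)$ of this point. Each of the other $k$ particles is joined to $S'$ by a path with at most $k+1\le2k$ vertices. By (\ref{eq:path}),
$$
1\le r(a)^2+\kappa k\big(r(a)+2\sqrt{2k}\,l\big)^2\le2\kappa k\big(r(a)+2\sqrt{2k}\,l\big)^2 .
$$
The curve $x_{S'}$ is an orthogonal projection of $x$, so its length is at most $l$. Therefore $r_0=\min_Jr$ and $\theta'=\theta(S',J)$ satisfy $r(a)\le r_0+l$ and $r_0\theta'\le l$. The first of these gives
$$
1\le\sqrt{2\kappa k}\,\big(r_0+4\sqrt k\,l\big).
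$$
Multiply by $\theta'$, and use $r_0\theta'\le l$ and $\theta'<\pi$:
$$
\theta'\le\sqrt{2\kappa k}\,\big(1+4\pi\sqrt k\big)\,l\le20k\sqrt\kappa\,l .\qedhere
$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

As in the earlier work on hard balls, we cut the trajectory into pieces on which the system splits, and use induction on the number of particles. Inequality (\ref{eq:low}) alone would cost a factor of order $n$ at the $n$-th step. We avoid this by carrying the angular length through the induction.

A \emph{block} consists of a set $S$ of particles and a list of collisions between them, ordered by time, with the following property. If $J=[a,b]$ is the interval from the first collision of the list to the last, then every collision of a particle of $S$ at a time in $(a,b)$ is in the list. In particular $S$ is isolated on $J$. Consecutive parts of the list again form blocks.

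A block is \emph{connected} if its collisions form a connected graph on $S$. A connected block with one particle has no collisions. One with two particles has a single collision, since two particles in uniform motion cannot meet twice without coinciding identically.

Put $\Lambda=50\sqrt\kappa$. We claim that for a connected block with $n\ge3$ particles the number $\nu$ of collisions satisfies
\begin{equation}
\label{eq:claim}
\nu\le\Lambda^{n-1}\theta(S,J).
\end{equation}
Suppose this is known for fewer than $n$ particles. Then, by Lemma \ref{lem:pi} and the cases of one and two particles, a connected block with $k<n$ particles has at most $\pi\Lambda^{k-1}$ collisions.

Call a connected block \emph{minimal} if it becomes disconnected when its first collision is deleted, or when its last collision is deleted. Consider a minimal block with $n$ particles, and write $\theta=\theta(S,J)$. After the deletion the graph has two components $S'$ and $S''$, with $n-k$ and $k$ particles, where $k\le n/2$. Both are isolated on $J$, because the deleted collision occurs at an end of $J$. With their own collisions they form connected blocks.

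The block $S''$ has at most $\pi\Lambda^{k-1}$ collisions. If $n-k=2$, then $S'$ has one collision. Otherwise, by induction and (\ref{eq:sub}), it has at most $20k\sqrt\kappa\,\Lambda^{n-k-1}\theta$. By (\ref{eq:low}),
$$
2+\pi\Lambda^{k-1}\le6\Lambda^{k-1}\le12n\sqrt\kappa\,\Lambda^{k-1}\theta .
$$
So for a minimal block
\begin{equation}
\label{eq:min}
\nu\le\Lambda^{n-1}\theta\,\big(20k\sqrt\kappa\,\Lambda^{-k}+12n\sqrt\kappa\,\Lambda^{k-n}\big)\le\tfrac12\Lambda^{n-1}\theta .
\end{equation}
Indeed, the first term in the parentheses is at most $20k\,50^{-k}\le0.4$. With $j=n-k\ge\max(2,n/2)$, the second is at most $24j\,50^{-j}<0.02$.

Now take any connected block with $n$ particles. Cut off the shortest connected initial part of its list, and repeat as long as possible. This gives minimal blocks whose angular lengths add up to at most $\theta(S,J)$, and a disconnected remainder. The remainder lies in the shortest connected final part of the whole list. That part is also minimal, and its angular length is at most $\theta(S,J)$. Adding the inequalities (\ref{eq:min}) for all these blocks, we get (\ref{eq:claim}).

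Finally, split the graph of all collisions of the chain into components, with $n_1,n_2,\dots$ particles. Each is a connected block. So the total number of collisions is at most $\sum\pi\Lambda^{n_j-1}\le\pi\Lambda^{N-1}<\Lambda^N$. \qed

\section{Chains with exponentially many collisions}

\label{sec:lower}

\subsection{Period doubling}

\begin{thm}
\label{thm:lower}
For each integer $m\ge0$ there is a collision chain of $228m+252$ identical particles in the plane which has at least $24\cdot2^m$ collisions with scattering angle $\pi/3$.
\end{thm}

This implies the lower bound in Theorem \ref{thm:main}. For $N\ge252$ choose $m$ with $228m+252\le N\le228m+479$. Then $K(N,d)\ge2^{m+4}>2^{N/228}$. For $3\le N<252$ we have $K(N,d)\ge K(3,1)=3>2^{N/228}$.

The chain is arranged in levels, each with a bounded number of particles, and the period doubles from one level to the next. A hierarchy of velocities is also used in \cite{BI}, but the mechanism here is different.

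Consider a slow stream of particles which must be turned back at a point $A$ at equal intervals of time. A fast particle crossing the stream at $A$ can do this, and is deflected. If it later retraces its path, it can do the same job again on the way back. So the fast stream needs only half the frequency of the slow one. The rest of the construction redirects the fast stream, so that it becomes the slow stream of the next level. For point particles all meetings must be exact, which dictates the numbers below.

\subsection{Particles in a wedge}

\label{sec:wedge}

We write points and vectors of the plane $\C$ as
$$
[\xi,\eta]=\sqrt3\,\xi+i\eta,\qquad\big|[\xi,\eta]\big|^2=3\xi^2+\eta^2 .
$$
The wedge $W=\{0\le\eta\le\xi\}$ has angle $\pi/6$. Reflections in its walls generate a group of order $12$.

It is enough to construct a chain in $W$ whose particles are also reflected from the walls as from mirrors. We require that no particle visits the vertex, that particles meet the walls at isolated times, and that no two of them are at the same point of a wall at once. Then the $12$ images of this motion form a collision chain in the plane. A reflection from a wall becomes a collision of two mirror images, which exchange velocities.

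Put
$$
P=[12,0],\qquad A=[12,4],\qquad Q=[66,66],\qquad B=[68,60].
$$
The points $P$ and $Q$ lie on the two walls. Consider five pieces of uniform motion:
$$
\begin{array}{c|c|c|c}
\mbox{piece}&\mbox{path}&\mbox{time}&\mbox{velocity}\\ \hline
a&P\to A&2\le t\le3&[0,4]\\
b&A\to B&3\le t\le31&[2,2]\\
c&Q\to B&30\le t\le31&[2,-6]\\
d&B\to8A=[96,32]&31\le t\le38&[4,-4]\\
e&\mbox{rest at }B&31\le t\le33&0
\end{array}
$$
Add their shifts in time by $4\Z$, and call all these pieces \emph{forward}. Then add the \emph{backward} pieces, obtained from the forward copies of $a,b,c,d$ by $t\to-t$. The family of copies of $e$ is already invariant under $t\to-t$. The whole collection will be called the \emph{cell}.

For $k\ge1$, \emph{level} $k$ is the image of the cell under
\begin{equation}
\label{eq:scale}
(t,z)\mapsto(2^kt,\,8^kz).
\end{equation}
This map multiplies velocities by $4^k$.

Level $0$ is the cell with one change. The pieces $a,b$ are replaced, before taking shifts and reversals, by the path
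\begin{equation}
\label{eq:base}
[4,0]\to[4,4]\to[8,0]\to B ,
\end{equation}
which visits these points at the times $-2,-1,1,31$. Its velocities are $[0,4]$, $[2,-2]$, $[2,2]$.

\subsection{Proof of Theorem \ref{thm:lower}}

For $k\ge1$, level $k$ lies in the strip $12\cdot8^k\le\xi\le12\cdot8^{k+1}$, and level $0$ lies in $4\le\xi\le96$. Level $k-1$ reaches the right edge of its strip only at the point $8^kA$. So different levels meet only at these points.

Within one level, the segments meet only at common ends. Indeed, along $a,b,d$ (or along (\ref{eq:base}) and $d$) the coordinate $\xi$ increases, except on the initial vertical segment. The segment $c$ has $66\le\xi\le68$ and touches the line $\xi-\eta=8$, which carries $b$, only at $B$.

We check the reflection law at each point of level $k$. We use the coordinates of the cell, with time taken modulo $4$.

\begin{enumerate}
\item An interior point of a segment is visited by one forward and one backward piece per period. If they are there together, they pass through each other. This is a collision with $w_+=w_-$.

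\item At $P$ and $Q$ a backward piece arrives at time $2$, and a forward piece leaves at time $2$. The segments $a$ and $c$ are orthogonal to the respective walls, so this is a mirror reflection. On level $0$ the same holds at $[4,0]$.

\item On level $0$, the path (\ref{eq:base}) obeys the mirror law at $[4,4]$ and $[8,0]$. At each of these points one of the two directions of motion passes at time $1$ and the other at time $3$. So they are never there together.

\item At $B$, two pieces end at time $3$ and two begin:
$$
[2,2],\ [2,-6]\quad\longrightarrow\quad[4,-4],\ [0,0].
$$
Momentum is preserved, and so is energy, since $16+48=64+0$. At time $1$ the reversed collision takes place. The particle at rest stays at $B$ from the first of these collisions to the second, and no other particle visits $B$ in between.

\item Let $k\ge1$. In the coordinates of level $k$, the forward pieces $d$ of level $k-1$ reach $A$ at the times $19+2\Z$, with velocity $[1,-1]$. The backward ones leave $A$ at the same times, with velocity $[-1,1]$. So at time $3$ two pieces end at $A$ and two begin:
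$$
[0,4],\ [1,-1]\quad\longrightarrow\quad[2,2],\ [-1,1].
$$
The total momentum is $[1,3]$ on both sides, and the squared speeds are $16$ and $4$ on both sides. At time $1$ the reversed collision takes place.
\end{enumerate}

Thus all meetings are binary and elastic, and the pieces can be joined into trajectories of particles.

At each of these events, as many pieces of a given level begin as end. So the number of particles on a level is constant in time. It equals the total duration of the pieces in one period, divided by the period. This is
$$
\frac{2(1+28+1+7)+2}4=19\quad\mbox{for }k\ge1,\qquad
\frac{2(33+1+7)+2}4=21\quad\mbox{for }k=0 .
$$

By item 5 and (\ref{eq:scale}), levels $m$ and $m+1$ interact only at times which are odd multiples of $2^{m+1}$. Hence levels $0,\dots,m$ form an isolated system for $|t|<2^{m+1}$. Restrict it to a slightly shorter closed interval whose ends are not collision times, and take its $12$ images. We get a collision chain in the plane with $12(21+19m)=228m+252$ particles.

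On level $0$ there is a collision at $B$ at every odd integer time. There are $2^{m+1}$ such times in our interval, which gives $24\cdot2^m$ collisions in the plane. In item 4 the relative velocity turns from $\pm[0,8]$ to $\pm[4,-4]$. With a suitable choice of labels the scattering angle is $\pi/3$. \qed

\section{Collision chains as limits of Newtonian motions}

\label{sec:newton}

\subsection{The $N$ body problem with small masses}

Consider $N$ bodies of equal mass $\mu>0$ in the plane:
\begin{equation}
\label{eq:N}
\ddot q_i=-\mu\sum_{j\ne i}\frac{q_i-q_j}{|q_i-q_j|^3},\qquad q_i\in\C .
\end{equation}
If $q(t)$ is a solution, then $\mu^{-1}q(\mu t)$ is a solution for unit masses. So small $\mu$ is equivalent to unit masses at large distances.

\begin{thm}
\label{thm:shadow}
Let $\gamma:[\alpha,\beta]\to\C^N$ be a binary path.
\begin{itemize}
\item[(a)] If $\gamma$ is a uniform limit of collision free solutions of (\ref{eq:N}) along a sequence $\mu\to0$, then $\gamma$ is a collision chain of identical particles.
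\item[(b)] Let $\gamma$ be such a chain, with $w_+\ne-w_-$ at every collision. Then for all small $\mu>0$ there is a collision free solution $q^\mu$ of (\ref{eq:N}) with the same end points as $\gamma$, such that $q^\mu\to\gamma$ uniformly as $\mu\to0$. The velocities converge at all times other than the collision times of $\gamma$.
\end{itemize}
\end{thm}

By Remark \ref{rem:label}, the condition in (b) can always be met by relabelling. Let us call the collisions of the limit path the \emph{encounters} of the family of solutions.

\begin{cor}
The largest number of encounters in a family of collision free solutions of (\ref{eq:N}) converging to a binary path as $\mu\to0$ is exactly $K(N,2)$. For $N\ge3$ it lies between $2^{N/228}$ and $50^N$.
\end{cor}

For example, take $N=228m+252$ unit masses. There are collision free solutions of positive energy which have $24\cdot2^m$ separate two body flybys, with scattering angles as close to $\pi/3$ as we please. Between encounters the bodies move almost uniformly. The upper bound concerns only the limit $\mu\to0$, since for a fixed $\mu$ a bound pair can pass its pericenter any number of times.

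A shadowing theorem of this kind was announced in \cite{FKM}. For nondegenerate chains in dimension at most $3$, with one collision at a time and with $w_+\ne\pm w_-$, a collision free shadowing orbit is given by Bolotin \cite[Theorem 2.2]{Bol2}. That theorem does not cover the chains of section \ref{sec:lower}. They have simultaneous collisions, and also collisions with $w_+=\pm w_-$.

As in \cite{Bol}, we attach to each collision its own parameters, in which the problem has a regular limit. One parameter will describe both a close passage with a finite deflection and a distant passage with almost none. The limit equations are then only piecewise smooth, and we solve them by a degree argument.

\subsection{Passage near a collision}

\label{sec:pass}

Suppose two bodies are close to each other and the rest stay away from them. Their center of mass has acceleration $O(\mu)$. Their relative position $y=q_i-q_j$ satisfies
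\begin{equation}
\label{eq:kep}
\ddot y=-\frac{2\mu y}{|y|^3}+f,\qquad|f|\le C_0\mu|y| .
\end{equation}
Define real $R,G$ by $\bar y\dot y=R+iG$. For $G>0$ introduce the radius and the center of Hamilton's hodograph, and twice the energy:
\begin{equation}
\label{eq:hod}
\rho=\frac{2\mu}G,\qquad u=\dot y-i\rho\frac y{|y|},\qquad E=|\dot y|^2-\frac{4\mu}{|y|}=|u|^2-\rho^2 .
\end{equation}
Differentiation gives
\begin{equation}
\label{eq:dot}
\begin{gathered}
\dot G=\mathrm{Im}(\bar yf),\qquad\dot\rho=-\frac{\rho^2\dot G}{2\mu},\qquad\dot u=f-i\dot\rho\frac y{|y|},\\
\dot E=2\langle f,\dot y\rangle,\qquad\dot R=E+\frac{2\mu}{|y|}+\langle y,f\rangle .
\end{gathered}
\end{equation}

For $f=0$ and $|u|>\rho$ the orbit is a Kepler hyperbola. We specify it by the time $\tau$ of the pericenter, the vector $u$, and the number $s=\rho-G\in\R$. Since $\rho G=2\mu$,
\begin{equation}
\label{eq:s}
0<\rho-s^+=G-s^-\le\sqrt{2\mu},\qquad s^\pm=\max(\pm s,0).
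\end{equation}
At the pericenter, $y=-iGu/(|u|(|u|+\rho))$ and $\dot y=(|u|+\rho)u/|u|$.

For independent real variables $\rho,G$ with $|\rho|<|u|$, define two uniform motions
\begin{equation}
\label{eq:lines}
y^\pm(t)=w_\pm\,(t-\tau)-\frac{iGu}{|u|^2},\qquad
w_\pm(u,\rho)=\frac{u}{1\mp i\rho/\sqrt{|u|^2-\rho^2}} .
\end{equation}
Note that $|w_+|=|w_-|=\sqrt{|u|^2-\rho^2}$. We will use (\ref{eq:lines}) with $(\rho,G)=(s^+,s^-)$. For $s>0$ this is a broken line with its corner at the origin. For $s<0$ it is a straight line missing the origin.

Every collision at a time $t_*$ with $w_+=e^{i\chi}w_-$, $0\le\chi<\pi$, is of this form. Its parameters are $\tau=t_*$ and
$$
u_*=w_+\big(1-i\tan(\chi/2)\big),\qquad s_*=|w_+|\tan(\chi/2)\ge0 .
$$
If the velocity turns clockwise, we apply everything to $\bar y$ instead of $y$.

Below, $c$ and $C$ are positive constants independent of $h$, $\mu$ and the parameters. The symbol $o(1)$ refers to $\mu\to0$ with $h$ fixed, uniformly in the parameters.

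\begin{lem}
\label{lem:pass}
Let $h>0$ be small, and let $\mu$ be small enough depending on $h$. Take $(\tau,u,s)$ within $h^2$ of $(t_*,u_*,s_*)$. Let $y$ be a solution of (\ref{eq:kep}) which at time $t_*$ has the same position and velocity as the hyperbola with these parameters. Then
\begin{equation}
\label{eq:bounds}
c\mu\le|y|\le Ch,\qquad|\dot y|\le C\qquad\mbox{for }|t-t_*|\le h .
\end{equation}
At $t=t_*\pm h$, the position and velocity of $y$ differ by $O(h^3)$ from those of the motion $y^\pm$ with $(\rho,G)=(s^+,s^-)$.
\end{lem}

\begin{proof}
On the hyperbola, $|\dot y|\le|u|+\rho\le C$, and $|y(\tau)|\le Ch^2$ by (\ref{eq:s}). So $|y(t_*)|\le Ch^2$.

As long as $(u(t),\rho(t))$ stays in a fixed small neighborhood of $(u_*,s_*)$, formula (\ref{eq:hod}) gives $|\dot y|\le C$, and so $|y|\le Ch$. Also $G=2\mu/\rho\ge c\mu$, and so $|y|\ge G/|\dot y|\ge c\mu$. Then (\ref{eq:dot}) gives $|\dot\rho|+|\dot u|\le Ch^2$. Hence $u$ and $\rho$ change by only $O(h^3)$, and they cannot leave the neighborhood. This proves (\ref{eq:bounds}). The argument applies on any subinterval around $t_*$ on which (\ref{eq:kep}) is known to hold.

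By (\ref{eq:dot}), $E$ and $G$ change by $O(\mu)$. So
$$
E=|u|^2-(s^+)^2+o(1)\ge c,\qquad G=s^-+o(1).
$$
Then $(|y|^2)\,\ddot{}=2\dot R\ge c$. Thus $|y|\ge c|t-t_0|$, where $t_0$ is the minimum point of $|y|$ on our interval. Together with $|y|\ge c\mu$ this gives $\int\mu|y|^{-1}dt=O(\mu|\ln\mu|)$. The same holds for the hyperbola, on which $R(\tau)=0$. Integrate $\dot R$ along the hyperbola from $\tau$ to $t_*$, and then along $y$:
$$
R(t)=E\,(t-\tau)+o(1).
$$

Let $t=t_*\pm h$. Then $\pm R\ge ch$. So $|y|\ge ch$ and $|\dot y|^2=E+o(1)$. We use the identity
\begin{equation}
\label{eq:y}
y=(R-iG)\frac{\dot y}{|\dot y|^2}.
\end{equation}
It shows that $y/|y|$ differs from $\pm\dot y/|\dot y|$ by at most $G/|R|$. Since $\rho G/|R|=O(\mu/h)$, the definition of $u$ becomes
$$
u(t)=\dot y\,\big(1\mp i\rho(t)/|\dot y|\big)+o(1).
$$
Hence $\dot y=w_\pm(u(t),\rho(t))+o(1)=w_\pm(u,s^+)+O(h^3)$. Substituting in (\ref{eq:y}), we get
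$$
y=w_\pm\,(t-\tau)-is^-w_\pm/|w_\pm|^2+O(h^3).
$$
If $s^-\ne0$, then $s^+=0$ and $w_\pm=u$. So this is (\ref{eq:lines}).
\end{proof}

\subsection{The limit equations}

\label{sec:limit}

Let $\gamma$ be as in Theorem \ref{thm:shadow}(b), with distinct collision times $t_1<\dots<t_n$. Choose times
$$
\alpha=\sigma_0<t_1<\sigma_1<\dots<t_n<\sigma_n=\beta .
$$
To each $t_k$ we attach a parameter $z_k\in\R^{4N}$. It consists of:
\begin{itemize}
\item the position and velocity at time $t_k$ of each body which does not collide at $t_k$;
\item the same data for the center of mass of each colliding pair;
\item the parameters $(\tau,u,s)$ of each colliding pair.
\end{itemize}
It defines two uniform motions $\Gamma_k^\pm$ of the whole system. In both of them the single bodies and the centers of mass move with the given data. The relative positions in the pairs are $y^\pm$, with $(\rho,G)=(s^+,s^-)$.

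For $z=(z_1,\dots,z_n)$, let $F_0(z)\in\R^{4Nn}$ be the collection of mismatches
\begin{equation}
\label{eq:F}
\begin{gathered}
\Gamma_1^-(\alpha)-\gamma(\alpha),\qquad\Gamma_n^+(\beta)-\gamma(\beta),\\
(\Gamma_k^+-\Gamma_{k+1}^-)(\sigma_k),\qquad(\dot\Gamma_k^+-\dot\Gamma_{k+1}^-)(\sigma_k),\qquad1\le k<n .
\end{gathered}
\end{equation}
The chain $\gamma$ corresponds to a zero $z^*$ of $F_0$.

The motions (\ref{eq:lines}) are smooth in $(\tau,u,\rho,G)$. Therefore
$$
F_0(z^*+\delta z)=D(\delta z)+O(|\delta z|^2),
$$
where $D$ is continuous, positively homogeneous and piecewise linear. It is obtained by linearizing in these variables and then putting
$$
(\delta\rho,\delta G)=(\delta s,0)\quad\mbox{if }s_*>0,\qquad
(\delta\rho,\delta G)=(\delta s^+,\delta s^-)\quad\mbox{if }s_*=0 .
$$
Here $\delta s^\pm=\max(\pm\delta s,0)$.

\begin{lem}
\label{lem:deg}
The map $D$ vanishes only at $0$, and its degree at $0$ is $\pm1$.
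\end{lem}

\begin{proof}
For $0\le\lambda\le1$ define $D_\lambda$ in the same way, but at collisions with $s_*=0$ put
$$
(\delta\rho,\delta G)=\big(\delta s^+-(1-\lambda)\delta s^-,\ \lambda\,\delta s^-\big).
$$
Then $D_1=D$, and $D_0$ is linear. For all $\lambda$ we have $\delta\rho\,\delta G\le0$, and $\delta\rho=\delta G=0$ only if $\delta s=0$. It suffices to show that $D_\lambda(\delta z)=0$ implies $\delta z=0$.

We use the monotonicity familiar from dispersing billiards. It is the counterpart of the positivity of the Hessian in \cite{FKM}. If $D_\lambda(\delta z)=0$, the variations of $\Gamma_k^\pm$ form a function $\xi(t)\in\C^N$ which is affine between the times $t_k$, possibly discontinuous at them, and zero at $\alpha$ and $\beta$. Put $g=\langle\xi,\dot\xi\rangle$. Between the times $t_k$ we have $\dot g=|\dot\xi|^2$.

Single bodies and centers of mass do not contribute to the jump of $g$ at $t_k$. For a colliding pair,
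\begin{equation}
\label{eq:dy}
\delta y^\pm(t_k)=-w_\pm\,\delta\tau-\frac{iu}{|u|^2}\,\delta G,\qquad\delta\dot y^\pm=\delta w_\pm .
\end{equation}
Since $|w_+|=|w_-|$ identically, $\langle w_+,\delta w_+\rangle=\langle w_-,\delta w_-\rangle$. So the jump of $\langle\delta y,\delta\dot y\rangle$ is
$$
-\delta G\,\langle iu,\delta w_+-\delta w_-\rangle/|u|^2 .
$$
It is zero if $s_*>0$. If $s_*=0$, then $\delta w_\pm=\delta u\pm i\,\delta\rho\,u/|u|$, and the jump equals $-2\,\delta\rho\,\delta G/|u|\ge0$.

Thus $g$ is nondecreasing and vanishes at both ends. It follows that $\dot\xi=0$. In particular $\delta w_\pm=0$ at all collisions. The identities
$$
\frac1{w_-}+\frac1{w_+}=\frac2u,\qquad\frac1{w_-}-\frac1{w_+}=\frac{2i\rho}{|w_+|\,u}
$$
then give $\delta u=0$ and $\delta\rho=0$.

Suppose that $\xi=0$ just before $t_k$, as is true for $k=1$. Then $\delta y^-(t_k)=0$ for each pair. If $s_*>0$, then $\delta G=0$. If $s_*=0$, then $w_-=u$, and the two terms of $\delta y^-(t_k)$ in (\ref{eq:dy}) are orthogonal. In both cases $\delta\tau=\delta G=0$. So $\delta z_k=0$, and $\xi=0$ just after $t_k$. By induction, $\delta z=0$.
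\end{proof}

\subsection{Proof of Theorem \ref{thm:shadow}}

(a) Away from its collisions, a body has acceleration tending to zero. So the limit motion is uniform there, and the velocities converge. Near a collision, the acceleration of the center of mass of the pair tends to zero. Since $|y|^2|\dot y|^2=E|y|^2+4\mu|y|$, we get from (\ref{eq:kep})
$$
|\dot E|\le2C_0\mu|y||\dot y|\le C\mu(1+|E|).
$$
Hence $E$ changes by $O(\mu)$ during the encounter, and in the limit $|w_+|=|w_-|$.

\medskip

(b) If $\gamma$ has no collisions, this is a regular perturbation of free motion. Otherwise we use the notation of section \ref{sec:limit}. Fix a small $h$, let $\mu$ be small enough depending on $h$, and let $|z-z^*|\le h^2$.

For each $k$ define a solution $q^{(k)}$ of (\ref{eq:N}) by its initial data at time $t_k$. The data of single bodies and centers of mass are read from $z_k$. The relative data of each pair are those of the hyperbola with parameters $(\tau,u,s)$.

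At time $t_k$ the different pairs and single bodies are at distances at least $c$ from each other. While they remain separated, (\ref{eq:kep}) holds for every pair, and by (\ref{eq:bounds}) all velocities are bounded. So they do remain separated for $|t-t_k|\le h$. By Lemma \ref{lem:pass}, $q^{(k)}$ has no collisions on this interval and stays within $O(h)$ of $\gamma$. At $t_k\pm h$ it is $O(h^3)$-close to $\Gamma_k^\pm$ in position and velocity.

On the rest of $[\sigma_{k-1},\sigma_k]$ the mutual distances in $\gamma$ are at least $ch$, and $\Gamma_k^\pm$ is $O(h^2)$-close to $\gamma$. So the forces there are $O(\mu/h^2)$, and $q^{(k)}$ stays $O(h^3)$-close to $\Gamma_k^\pm$ in position and velocity.

Define $F_\mu(z)$ by (\ref{eq:F}), with $q^{(k)}$ in place of $\Gamma_k^\pm$. These solutions have no collisions, so $F_\mu$ is continuous on the ball $|z-z^*|\le h^2$. On the boundary of the ball, for small $h$,
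$$
|F_\mu(z)-D(z-z^*)|\le Ch^3<ch^2\le|D(z-z^*)| .
$$
By Lemma \ref{lem:deg}, $F_\mu$ has a zero in the ball.

For this zero the solutions $q^{(k)}$ join into one collision free solution with the same end points as $\gamma$. It is $O(h)$-close to $\gamma$. Outside the $h$-neighborhoods of the collision times its velocity is $O(h^2)$-close to $\dot\gamma$. It remains to let $h$ tend to zero slowly enough as $\mu\to0$. \qed

\end{document}
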